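\documentclass[12pt,oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Su}{\mathcal S}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\Ob}{\overline\Omega}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}

\title[Strong Approximation to Composite Moduli]{Strong Approximation to Composite Moduli for the Relative Character Variety of the Four-Times Punctured Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
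Let $\Gamma$ be the group generated by the Vieta involutions of
$$X^2+Y^2+Z^2=XYZ+AX+BY+CZ+D,$$
and let $N$ be any integer whose prime factors exceed an absolute constant. For nondegenerate parameters we prove that $\Gamma$ is transitive on the solutions modulo $N$, once those lying above reductions of finite complex orbits are removed. The action is in fact transitive on tuples of length up to about $p^2$, where $p$ is the least prime factor of $N$, subject only to the obvious constraints. For degenerate parameters other than those of the Cayley cubic we find all the orbits. We deduce an open image theorem for the closure in the profinite points of any infinite integral orbit.
\end{abstract}
\maketitle

\section{Introduction}
The positive integer solutions of the Markoff equation $X^2+Y^2+Z^2=3XYZ$ form one orbit under the three Vieta involutions. Baragar \cite{Bar} conjectured the same for the nonzero solutions modulo a prime. Bourgain, Gamburd, and Sarnak \cite{BGS} proved this for almost all primes and Chen \cite{Ch24} for all large primes. A recent preprint of Jabara \cite{Jab} treats every $p\ge5$. Strong approximation, however, concerns all moduli at once, and here less is known. Squarefree moduli with restricted prime factors are treated in \cite{BGS} and by Meiri and Puder \cite{MP}. Jang \cite{Jang}, extending a result of Bourgain, Gamburd, and Sarnak, passes from $p$ to its powers on the Markoff surface and some of its relatives.

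We consider the surfaces $\Su=\Su_{A,B,C,D}$ with integer parameters given by
\begin{equation}\label{eq:S}
X^2+Y^2+Z^2=XYZ+AX+BY+CZ+D,
\end{equation}
and the group $\Gamma$ generated by
\[\begin{split}
&V_1:(x,y,z)\mapsto(A+yz-x,y,z),\\
&V_2:(x,y,z)\mapsto(x,B+xz-y,z),\\
&V_3:(x,y,z)\mapsto(x,y,C+xy-z).
\end{split}\]
The parameters $(0,0,0,4)$ give the Cayley cubic, which is always excluded. Following Kingsbury-Neuschotz \cite{KN}, let $E(p)\subset\Su(\F_p)$ be the union of the reductions of the finite complex orbits, which were classified by Lisovyy and Tykhyy \cite{LT}. This set has bounded size. Put $\Su^*(p)=\Su(\F_p)\setminus E(p)$. The parameters are \textit{degenerate} (in $\Z$, or modulo $p$) if $A=B$ and $4D+A^2=8C+16$ after permuting $A,B,C$ and changing an even number of their signs.

The main theorem of \cite{KN} is that $\Gamma$ is transitive on $\Su^*(p)$ for nondegenerate parameters and $p$ in a set of density one. All large primes are reached there in two subfamilies, using lower bounds on orbit sizes from \cite{Ch26} and \cite{dCLM}. For $A=B=C=0$, Jiang \cite{Jiang} gives an explicit threshold. The cases of squarefree moduli, prime powers, and general moduli are proposed in \cite{KN} as open problems. We settle all three away from small primes. Write $\Su^*(N)$ for the set of points of $\Su(\Z/N\Z)$ which reduce into $\Su^*(p)$ for every prime $p\mid N$, and define $\Su^*(\Z_p)$ likewise.

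\begin{theorem}\label{th:main}
There is an absolute constant $p_0$ with the following property. If every prime $p\mid N$ exceeds $p_0$, and $(A,B,C,D)$ is nondegenerate modulo each such $p$, then $\Gamma$ acts transitively on $\Su^*(N)$.
\end{theorem}

Many points can be moved at the same time. Let $H=H_p$ be the group of even sign changes of the coordinates which preserve $\Su$ modulo $p$. It commutes with $\Gamma$, and is trivial unless $p$ divides two of $A,B,C$. Call a tuple of points modulo $N$ \textit{separated} if, for each $p\mid N$, its entries reduce into distinct $H_p$-orbits. Let $m_p=|\Su^*(p)/H_p|\sim p^2/|H_p|$.

\begin{theorem}\label{th:multiple}
Under the hypotheses of Theorem \ref{th:main}, $\Gamma$ induces the alternating or symmetric group on $\Su^*(p)/H_p$ for each $p\mid N$. If $r\le m_p-5$ for all $p\mid N$, then $\Gamma$ is transitive on the separated $r$-tuples in $\Su^*(N)$.
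\end{theorem}

For an integral orbit we obtain a statement involving every prime. It is the analogue of the strong approximation theorem for Zariski dense matrix groups \cite{MVW}.

\begin{theorem}\label{th:adelic}
Let $(A,B,C,D)$ be nondegenerate, and let $P\in\Su(\Z)$ have infinite orbit. There are a finite set of primes $\Sigma$ and a compact open set $U\subset\prod_{p\in\Sigma}\Su(\Z_p)$ such that the closure of $\Gamma P$ in $\Su(\widehat\Z)$ is
$$U\times\prod_{p\notin\Sigma}\Su^*(\Z_p).$$
If $\Su(\mathbb C)$ has no finite orbit, this closure is open in $\Su(\widehat\Z)$.
\end{theorem}

For parameters that are degenerate modulo $p$, the set $\Su^*(p)$ splits into two or four invariant sets $\Su_j(p)$, distinguished by Legendre symbols \cite[Theorem 10.1]{KN}. There is no further obstruction.

\begin{theorem}\label{th:degenerate}
Suppose that every prime $p\mid N$ exceeds $p_0$ and has $(A,B,C,D)\not\equiv(0,0,0,4)\pmod p$. For each $p\mid N$ let $\Omega_p$ be $\Su^*(p)$ if the parameters are nondegenerate modulo $p$, and any one of the $\Su_j(p)$ otherwise. Then the points of $\Su(\Z/N\Z)$ which reduce into every $\Omega_p$ form a single orbit. Theorem \ref{th:multiple} holds with $\Omega_p$ in place of $\Su^*(p)$. So does Theorem \ref{th:adelic}, for all parameters other than $(0,0,0,4)$, with $\Omega_p$ chosen to contain $P$.
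\end{theorem}

\begin{remark}[What is not proved]
We do not compute $p_0$, and we do not determine the orbits modulo smaller primes. Nor do we address expansion. The proofs use the classification of finite simple groups, through \cite{GM}.
\end{remark}

\subsection{Outline of the Paper}
Section \ref{sec:conics} recalls the conic sections and the results we need from \cite{KN}. Our main tool, in Section \ref{sec:galois}, is the Galois action on the fundamental group. Inertia at $p$ normalizes the mapping class group and rotates the conic sections. For all but boundedly many conics these rotations form a group of bounded index, however small the order of the Dehn twist may be. The computation rests on the work of Weil and Ihara on Jacobi sums \cite{Weil,Ih86}, and is an arithmetic counterpart of Jimbo's formula for Painlev\'e VI \cite{Jim}. The closest earlier idea is due to Chen \cite{Ch26}, who bounds orbits below for $A=B=C=0$ by finding bad reduction at a cusp, at a suitably chosen place above $p$.

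In Section \ref{sec:opening} the rotations settle the case of prime modulus. In Section \ref{sec:alt} we apply them to pairs of points and obtain the alternating group. Section \ref{sec:powers} lifts to prime powers, and Section \ref{sec:composite} combines different primes. The use of \cite{GM}, and of alternating groups to separate primes, follows Meiri and Puder \cite{MP}. The $p$-adic use of powers of Dehn twists follows Jang \cite{Jang} and Cantat and Jang \cite{CJ}. Section \ref{sec:deg} supplies the one lemma that needs a different proof for degenerate parameters.

Throughout, $p$ is a sufficiently large prime and $(A,B,C,D)\not\equiv(0,0,0,4)\pmod p$. All implied constants are absolute.

\section{Analysis of the Conic Sections}\label{sec:conics}
Let $\Gamma^+$ be the group of words of even length. It contains the Dehn twists $D_1=V_3V_2$, $D_2=V_3V_1$, $D_3=V_2V_1$, and is generated by the first two. Let $C_i(t)$ be the section of $\Su$ on which the $i$th coordinate is $t$. We give definitions and statements for $i=1$. Those for $i=2,3$ are obtained by permuting coordinates and parameters.

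Let $t=\chi+\chi^{-1}$, with $t^2-4$ invertible. As in \cite[Section 5]{KN}, the substitution
\begin{equation}\label{eq:param}
y=-\frac{2B+Ct}{t^2-4}+u+v,\qquad z=-\frac{2C+Bt}{t^2-4}+\chi u+\chi^{-1}v
\end{equation}
turns $C_1(t)$ into $uv=f_1(t)/(t^2-4)^2$, where
$$f_1(t)=(t^2-4)(t^2-At-D)+B^2+C^2+BCt.$$
\textit{Rotation by $w$} is the map $(u,v)\mapsto(wu,w^{-1}v)$. The twist $D_1$ is rotation by $\chi^2$, and $V_3$ exchanges $u$ and $v$. The partial derivative $F_z=2z-xy-C$ of the equation satisfies
\begin{equation}\label{eq:Fz}
F_z=(\chi-\chi^{-1})(u-v),\qquad F_z^2=(xy+C)^2-4(x^2+y^2-Ax-By-D).
\end{equation}

The \textit{type} of $t\in\F_p\setminus\{\pm2\}$ is $\epsilon=\bigl(\frac{t^2-4}p\bigr)$. Then $\chi$ lies in the subgroup $\T_\epsilon\subset\F_{p^2}^\times$ of order $p-\epsilon$. As an affine map of the plane $x=t$, the twist $D_1$ has order dividing $(p-\epsilon)/2$ if $t$ has type $\epsilon$, and order $p$ if $t=\pm2$. Note that $(p-1)/2$ and $(p+1)/2$ are coprime. We call $t$ \textit{regular} if $(t^2-4)f_1(t)\ne0$. In that case $\T_\epsilon$ acts simply transitively on the $\F_p$-points of $C_1(t)$ by rotations.

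\begin{lemma}\label{lem:zeros}
There is $\nu\in\{2,4\}$ such that, for all but $O(1)$ regular $t$, the function $y^2-4$ has exactly $\nu$ simple zeros on $C_1(t)$ over $\overline\F_p$. They make up one or both of the fibers $y=\pm2$, and any other zero is double. The same holds for $z^2-4$, possibly with another $\nu$.
\end{lemma}
\begin{proof}
By \eqref{eq:Fz}, the two zeros of $y\mp2$ coincide exactly when
$$4(A\pm C)t+C^2+4D\pm8B-16=0.$$
These two polynomials in $t$ both vanish identically only for the Cayley parameters.
\end{proof}

We use the following results of Kingsbury-Neuschotz.

\begin{theorem}[\cite{KN}, Theorem 1.2, Lemma 6.2, and Proposition 9.6]\label{th:KN}\leavevmode
\begin{enumerate}
\item If the parameters are nondegenerate modulo $p$, one $\Gamma$-orbit contains all but $O(p^{1/2})$ points of $\Su(\F_p)$, and $f_1$ is not a square in $\overline\F_p[t]$.
\item If $p$ is large in terms of $L$ alone, every orbit with at most $L$ points lies in $E(p)$.
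\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:large}
There are at most four $\Gamma$-orbits, which we call \emph{large}, whose union omits $O(p^{1/2})$ points of $\Su(\F_p)$. After permuting the coordinates if necessary, each large orbit $\Omega$ has the following properties.
\begin{enumerate}
\item $|\Omega|\gg p^2$, $H\Omega=\Omega$, and $\Gamma^+$ is transitive on $\Omega$.
\item For each $\epsilon=\pm1$, the twist $D_1$ has a cycle on $\Ob=\Omega/H$ of length $(p-\epsilon)/d$ with $d\in\{2,4,8\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The degenerate case is proved in Section \ref{sec:deg}. Otherwise let $\Omega$ be the orbit in Theorem \ref{th:KN}(1), which is $H$-stable because of its size. By Weil's bound, $f_1(t)$ is a square for $\gg p$ regular $t$. Each such $t$ gives a point with $u=v$, which is fixed by $V_3$. One of these points lies in $\Omega$, so $\Gamma^+$ is transitive. For (2), choose a regular $t$ for which $\chi$ generates $\T_\epsilon$. Then $C_1(t)$ meets $\Omega$, and passing to $\Ob$ at most halves the length of a cycle.
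\end{proof}

\section{The Galois Action on the Conic Sections}\label{sec:galois}
\subsection{Representations}
Let $\Pi$ be the profinite completion of $\langle g_1,\dots,g_4\mid g_1g_2g_3g_4=1\rangle$, and put $g_0=g_1g_2$. For a representation $\rho$ of $\Pi$ in $\SL_2$, write $\tr\rho(g_j)=\tau_j=\lambda_j+\lambda_j^{-1}$ for $1\le j\le4$. The point
$$(x,y,z)=\bigl(\tr\rho(g_1g_2),\ \tr\rho(g_2g_3),\ -\tr\rho(g_1g_3)\bigr)$$
lies on the surface \eqref{eq:S} with
\begin{equation}\label{eq:ABCD}
\begin{gathered}
A=\tau_1\tau_2+\tau_3\tau_4,\qquad B=\tau_1\tau_4+\tau_2\tau_3,\qquad C=-\tau_1\tau_3-\tau_2\tau_4,\\
D=4-\tau_1^2-\tau_2^2-\tau_3^2-\tau_4^2-\tau_1\tau_2\tau_3\tau_4.
\end{gathered}
\end{equation}
Every complex quadruple arises in this way, and the pure mapping class group acts on the surface as $\Gamma^+$; see \cite{CL}. The roots of $f_1$ are the numbers $b_j+b_j^{-1}$, where
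$$(b_1,b_2,b_3,b_4)=(\lambda_1\lambda_2,\ \lambda_1/\lambda_2,\ \lambda_3\lambda_4,\ \lambda_4/\lambda_3).$$
In particular, integer parameters come from algebraic units $\lambda_j$ of bounded degree.

The trace of any word in the $g_j$ is an integer polynomial in $\tau_1,\dots,\tau_4,x,y,z$. Hence $\operatorname{Out}(\Pi)$ acts on the tuples $(\tau_1,\dots,\tau_4,x,y,z)$ that come from continuous representations over $\overline\Z_p$, $\overline\Z_p/p^2$, or $\overline\F_p$, compatibly with reduction. For $\chi\in\overline\F_p^\times$ let $[\chi]\in\overline\Z_p$ be its Teichm\"uller lift. For a trace $t=\chi+\chi^{-1}$ put $\tilde t=[\chi]+[\chi]^{-1}$.

Let $\widehat F$ be the geometric fundamental group of $\mathbb P^1\setminus\{0,1,\infty\}$ at the tangential base point $\overrightarrow{01}$, with its standard generators $\mathsf x,\mathsf y$. An element $\sigma\in\operatorname{Gal}(\overline\Q/\Q)$ acts by
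\begin{equation}\label{eq:GT}
\mathsf x\mapsto\mathsf x^{c},\qquad \mathsf y\mapsto f_\sigma(\mathsf x,\mathsf y)^{-1}\,\mathsf y^{c}\,f_\sigma(\mathsf x,\mathsf y),
\end{equation}
where $c=c(\sigma)$ is the cyclotomic character and $f_\sigma$ lies in the closed commutator subgroup. The group $\widehat F$ is also the profinite pure mapping class group, with $\mathsf x$ and $\mathsf y$ the twists about $g_1g_2$ and $g_2g_3$. Let $\Pi'$ and $\Pi''$ be the closed subgroups of $\Pi$ generated by $g_1,g_2$ and by $g_3,g_4$.

\begin{theorem}[see \cite{Ih94} and the appendix of \cite{Nak}]\label{th:ihara}
The group $\operatorname{Gal}(\overline\Q/\Q)$ acts on $\Pi$ in such a way that:
\begin{enumerate}
\item $\sigma\gamma\sigma^{-1}=\sigma(\gamma)$ in $\operatorname{Out}(\Pi)$ for $\gamma\in\widehat F$, and $\sigma(g_j)$ is conjugate to $g_j^c$;
\item the isomorphisms $\widehat F\to\Pi'$ and $\widehat F\to\Pi''$ sending $(\mathsf x,\mathsf y)$ to $(g_0^{-1},g_2)$ and to $(g_0,g_3)$ are equivariant.
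\end{enumerate}
\end{theorem}

In the references this appears as an action on the pure mapping class group of the five-times punctured sphere. It is given by \eqref{eq:GT} on each of the pairs $(x_{12},x_{23})$ and $(x_{45},x_{34})$ of standard generators. The group $\Pi$ is the kernel of the equivariant map forgetting the third puncture, with $g_2=x_{23}$, $g_3=x_{34}$, and $g_0=x_{12}^{-1}x_{45}$. Part (2) follows because $x_{45}$ commutes with the first pair and $x_{12}$ with the second.

By (1), each $\sigma$ carries a finite $\Gamma^+$-orbit bijectively onto a $\Gamma^+$-orbit. If it preserves the orbit, it normalizes the permutation group induced by $\Gamma^+$.

\subsection{The Action of Inertia}
Choose an isomorphism $\iota:\overline\Q_p\to\mathbb C$. It determines an inertia group $I\subset\operatorname{Gal}(\overline\Q/\Q)$ at $p$, which fixes the roots of unity of order prime to $p$. Let $q=p^e$, let $\Z_q$ be the unramified extension of $\Z_p$ with residue field $\F_q$, and let $\varphi$ be its Frobenius. The Lubin--Tate character $\psi:I\to\Z_q^\times$ is surjective, and its norm is the $p$-adic component of $c$.

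Let $\zeta,\zeta'$ be $(q-1)$st roots of unity with $\zeta,\zeta',\zeta\zeta'\ne1$. Write $\iota\zeta=\exp(2\pi is)$ and $\iota\zeta'=\exp(2\pi is')$ with $0<s,s'<1$. Set $n(\zeta,\zeta')=1$ if $s+s'<1$, and $n(\zeta,\zeta')=0$ otherwise. Let $L$ be the character of $\widehat F$ with values $\zeta,\zeta'$ on $\mathsf y,(\mathsf{xy})^{-1}$. Then $H^1(\widehat F,L)$ is an eigenline in the cohomology of a Fermat curve, on which Galois acts through a Jacobi sum Hecke character \cite{Weil,Ih86}. Its restriction to inertia is determined by its infinity type \cite[\S7]{ST}. Explicitly, precomposition with $\sigma\in I$ is multiplication by
\begin{equation}\label{eq:jacobi}
J_\sigma(\zeta,\zeta')=\prod_{i=0}^{e-1}\varphi^{-i}(\psi(\sigma))^{\,n(\zeta^{p^i},\,\zeta'^{p^i})}.
\end{equation}
Other conventions replace $n$ by $1-n$ or $-n$ throughout, which has no effect on Proposition \ref{prop:rotation}.

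\begin{lemma}\label{lem:pants}
Let $\chi,\lambda,\mu$ be $(q-1)$st roots of unity with $\chi^2\ne1$ and $\chi\lambda^{\pm1}\mu^{\pm1}\ne1$. Let $\rho:\widehat F\to\SL_2(\overline\Z_p)$ be continuous, with
$$\rho(\mathsf x)=\diag(\chi,\chi^{-1}),\qquad\tr\rho(\mathsf y)=\lambda+\lambda^{-1},\qquad\tr\rho(\mathsf{xy})=\mu+\mu^{-1}.$$
Put $(\zeta_1,\zeta_2,\zeta_3,\zeta_4)=\bigl(\chi\lambda\mu,\frac\chi{\lambda\mu},\frac\mu{\chi\lambda},\frac\lambda{\chi\mu}\bigr)$. If $\sigma$ is a square in $I$, then $\rho\circ\sigma=\delta\rho\delta^{-1}$, where
$$\delta=\diag\bigl(J_\sigma(\zeta_1,\zeta_2),\,J_\sigma(\zeta_3,\zeta_4)\bigr)^{\pm1}.$$
The sign depends only on orientation conventions.
\end{lemma}
\begin{proof}
We realize $\rho$ as the monodromy of Euler's hypergeometric integral. Let $L$ be the character of $\Pi$ with $L(g_j)=\zeta_j$, and let $W$ be the dual of $H^1(\Pi,L)$. Automorphisms of $\Pi$ which preserve $L$ act on $W$, and inner automorphisms act by scalars. A cocycle is an action of $\Pi$ on the affine line with linear part $L$. If $e_j$ is the fixed point of $g_j$, then $d_1=e_1-e_2$ and $d_2=e_2-e_3$ form a basis of $W$.

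Let $T_1$ conjugate $g_1,g_2$ by $g_1g_2$, and let $T_2$ conjugate $g_2,g_3$ by $g_2g_3$, each fixing the other generators. These represent $\mathsf x,\mathsf y$, or both their inverses. On $W$ they act by
\[\begin{split}
T_1&:\ d_1\mapsto\zeta_1\zeta_2d_1,\qquad d_2\mapsto d_2+(1-\zeta_1)d_1,\\
T_2&:\ d_1\mapsto d_1+\zeta_2(1-\zeta_3)d_2,\qquad d_2\mapsto\zeta_2\zeta_3d_2.
\end{split}\]
Thus $\chi^{-1}T_1$ and $\lambda T_2$ have determinant one and traces $\chi+\chi^{-1}$ and $\lambda+\lambda^{-1}$. Their product has trace $\chi^{-1}\lambda\zeta_2(1+\zeta_1\zeta_3)=\mu+\mu^{-1}$. The hypotheses make $\rho$ irreducible, so it is conjugate to the representation defined by this pair.

The eigenlines of $T_1$ are spanned by $e_1-e_2$ and $e_3-e_4$. They are dual to $H^1(\Pi',L)$ and $H^1(\Pi'',L)$. By Theorem \ref{th:ihara}(2), any $\sigma\in I$ acts on them by $J_\sigma(\zeta_1,\zeta_2)$ and $J_\sigma(\zeta_3,\zeta_4)$. Theorem \ref{th:ihara}(1) now gives $\rho\circ\sigma=\delta\rho\delta^{-1}$ up to a character $\widehat F\to\{\pm1\}$. Such characters are Galois invariant by \eqref{eq:GT}, so the character disappears when $\sigma$ is squared.
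\end{proof}

Let $r_1,\dots,r_4$ be the roots of $f_1$ in $\overline\F_p$. The numbers $\iota\tilde r_j$ are real and lie in $[-2,2]$.

\begin{proposition}\label{prop:rotation}
Let the $\lambda_j$ be roots of unity of order prime to $p$ whose parameters \eqref{eq:ABCD} reduce to the given ones. Let $w_+\in\Z_p^\times$, and let $w_-\in\Z_{p^2}^\times$ have norm one. Then some $\sigma\in I$, with $p$-adic cyclotomic character $w_+^4$, has the following property. For every regular $t\in\F_p$, of type $\epsilon$, it acts on the $\overline\Z_p$-points of the conic $x=\tilde t$ as rotation by $w_\epsilon^{4a}$. Here $a=a_\iota(t)$ is an integer independent of $w_\pm$, and
$$a=\pm\bigl(\#\{j:\iota\tilde r_j>\iota\tilde t\}-2\bigr).$$
\end{proposition}
\begin{proof}
Take $e$ even with $\lambda_j^{q-1}=1$ for all $j$, and write $\tilde t=\chi+\chi^{-1}$. Consider representations with $\rho(g_0)=\diag(\chi,\chi^{-1})$. The traces $\tau_j$ prescribe the diagonal entries of $\rho(g_2)$ and $\rho(g_3)$, and hence the product of the off-diagonal entries of each. These products are units because $t$ is regular, and there is no other constraint. Expanding $y$ and $z$ gives \eqref{eq:param} with
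\begin{equation}\label{eq:glue}
u=\rho(g_2)_{12}\,\rho(g_3)_{21},\qquad v=\rho(g_2)_{21}\,\rho(g_3)_{12}.
\end{equation}
So every point of the conic comes from a representation. This much holds for any units $\lambda_j$ and any lift of $t$.

Let $\sigma$ be a square in $I$. By Lemma \ref{lem:pants}, it conjugates $\rho|_{\Pi'}$ and $\rho|_{\Pi''}$ by diagonal matrices $\delta'$ and $\delta''$. By \eqref{eq:glue} it multiplies $u$ by $(\delta'_{11}/\delta'_{22})(\delta''_{22}/\delta''_{11})$. Since $\mathsf x$ corresponds to $g_0^{-1}$ in $\Pi'$ and to $g_0$ in $\Pi''$, the lemma is applied to $\Pi'$ with the basis vectors exchanged. The two factors therefore carry the same sign, and $\sigma$ is rotation by the following number or its inverse:
$$\frac{J_\sigma(\chi b_1,\chi/b_1)\,J_\sigma(\chi b_3,\chi/b_3)}{J_\sigma(\chi^{-1}b_2,\chi^{-1}/b_2)\,J_\sigma(\chi^{-1}b_4,\chi^{-1}/b_4)}.$$
Put $a(\chi)=\sum_jn(\chi b_j,\chi/b_j)-2$. We have $n(\zeta^{-1},\zeta'^{-1})=1-n(\zeta,\zeta')$. Also the multiset $\{b_j^{\pm1}\}$ is stable under $p$th powers, because $f_1\in\F_p[t]$. By \eqref{eq:jacobi}, the number above is therefore $\prod_i\varphi^{-i}(\psi(\sigma))^{a_i}$, with
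$$a_i=a(\chi^{p^i})=\epsilon^ia(\chi).$$
Take $\sigma=\sigma_0^2$, where $\psi(\sigma_0)$ has norm $w_+w_-$ in $\Z_{p^2}$. The product is then $w_\epsilon^{4a(\chi)}$, and the cyclotomic character is $w_+^4$. Finally, if $\operatorname{Im}\iota\chi>0$, then $n(\chi b,\chi/b)=1$ exactly when $\operatorname{Re}\iota b>\operatorname{Re}\iota\chi$.
\end{proof}

Call $t\in\F_p$ \textit{free} if it is regular and $a_\iota(t)\ne0$ for some $\iota$. The next lemma uses the classical discriminant argument of Schur and Fekete.

\begin{lemma}\label{lem:free}
Fewer than $100$ regular values of $t$ fail to be free.
\end{lemma}
\begin{proof}
Suppose that $t_1,\dots,t_s$ are distinct, regular, and not free, with $s\ge1$. For each $\iota$, all the $\iota\tilde t_i$ lie between the second and third of the $\iota\tilde r_j$. Let $L_\iota$ be the length of this interval. If every $r_j$ were $\pm2$, this would force $f_1=(t^2-4)^2$, which gives the Cayley parameters. So some $\tilde r_j$ equals $b+b^{-1}$ with $b^2$ of order $d>1$. The mean of $(\iota\tilde r_j)^2$ over conjugates is $2+2\mu(d)/\phi(d)\le3$. As $L_\iota\le2+|\iota\tilde r_j|$, the mean of $L_\iota$ is at most $2+\sqrt3$.

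On an interval of length $L$, the monic Chebyshev polynomial of degree $i$ is bounded by $2(L/4)^i$. Hadamard's inequality for the Vandermonde determinant therefore gives
$$\prod_{i<i'}|\iota\tilde t_i-\iota\tilde t_{i'}|\le(4s)^{s/2}(L_\iota/4)^{s(s-1)/2}.$$
The determinant is a nonzero algebraic integer. Taking geometric means over conjugates, we get $1\le4s\bigl((2+\sqrt3)/4\bigr)^{s-1}$, so $s<100$.
\end{proof}

\section{Opening}\label{sec:opening}
\begin{proposition}\label{prop:opening}
The union of the large orbits is $\Su^*(p)$.
\end{proposition}
\begin{proof}
Let $P\in\Su(\F_p)$ lie outside the large orbits, and suppose that one of its coordinates is free. Proposition \ref{prop:rotation} gives at least $(p-1)/8$ Galois images of $P$ in $\Su(\F_p)$. Their $\Gamma^+$-orbits all have the same size, so none of them lies in a large orbit. This contradicts Lemma \ref{lem:large}. Hence, by Lemma \ref{lem:free}, only $O(1)$ points lie outside the large orbits. They belong to $E(p)$ by Theorem \ref{th:KN}(2). Conversely $E(p)$ is invariant and bounded, so it meets no large orbit.
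\end{proof}

\section{The Alternating Group}\label{sec:alt}
Fix a large orbit $\Omega$, and put $m=|\Ob|$.

\begin{proposition}\label{prop:alt}
The group induced by $\Gamma^+$ on $\Ob$ contains $\Alt(m)$.
\end{proposition}

Let $G$ be the group induced by $\Gamma^+$ on $\Omega$, and let $\mathcal N$ be its normalizer in $\Sym(\Omega)$. An element $\sigma$ from Proposition \ref{prop:rotation} sends some point of each large orbit to an $\F_p$-point. It therefore permutes the large orbits, and $\sigma^{12}$ preserves each of them. Thus:
\begin{quote}
$(*)$ For each $i$, each $\iota$, and all $w_+\in\T_+$, $w_-\in\T_-$, some element of $\mathcal N$ rotates $\Omega\cap C_i(t)$ by $w_\epsilon^{48a_\iota(t)}$ for every regular $t$, where $\epsilon$ is the type of $t$.
\end{quote}
Conics of the two types can thus be rotated independently.

Call a coordinate value \textit{generic} if it is free and is not among the exceptions in Lemma \ref{lem:zeros}. Only $O(1)$ values are not generic. Suppose that $x(P)$ is generic of type $\epsilon$, and rotate $P$ by $w^d$, where $w\in\T_\epsilon$ and $d\ne0$ is bounded. Then $y^2-4$ is not a square in $\overline\F_p(w)$. By Weil's bound:
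\begin{quote}
$(**)$ Along such a family of rotations, $y$ takes $\gg p$ values of each type.
\end{quote}
Call a pair $(P,Q)$ \textit{mixed} if, for some $i$, the $i$th coordinates of $P$ and $Q$ are generic and of opposite types.

\begin{lemma}\label{lem:pairs}
Let $\mathcal R$ be an orbit of $\mathcal N$ on $\Omega\times\Omega$. If it contains a mixed pair, then $|\mathcal R|\gg p^4$. Otherwise every pair in $\mathcal R$ has the form $(P,hP)$ with $h\in H$.
\end{lemma}
\begin{proof}
Let $(P,Q)\in\mathcal R$ be mixed, say in the first coordinate. Use $(*)$ to rotate $P$ until $y(P)$ is regular. Keeping $P$ fixed, use $(**)$ to rotate $Q$ to points with $\gg p$ different generic second coordinates, of type opposite to that of $y(P)$. Each of these points can be rotated in its second conic to $\gg p$ points, still fixing $P$. So $P$ has $\gg p^2$ partners in $\mathcal R$, and by transitivity so has every point.

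Now suppose that no pair in $\mathcal R$ is mixed. Take $(P,Q)\in\mathcal R$ with all six coordinates generic. The first coordinates $t=\chi+\chi^{-1}$ and $t'=\chi'+\chi'^{-1}$ have a common type $\epsilon$. Choose $\iota$ with $a=a_\iota(t)\ne0$, and put $a'=a_\iota(t')$. By $(*)$, rotating by $w^{48a}$ and $w^{48a'}$ gives pairs $(P_w,Q_w)\in\mathcal R$ for $w\in\T_\epsilon$. All but $O(1)$ of them have six generic coordinates, and for these $y(P_w)$ and $y(Q_w)$ have the same type. By Weil's bound,
$$\bigl(y(P_w)^2-4\bigr)\bigl(y(Q_w)^2-4\bigr)$$
is a square in $\overline\F_p(w)$. By Lemma \ref{lem:zeros}, its two factors have the same simple zeros. Counting these gives $|a|=|a'|$. Replacing $\chi'$ by its inverse if necessary, we may assume $a=a'$.

Let $(u,v)$ and $(u',v')$ be the coordinates \eqref{eq:param} of $P$ and $Q$. In the variable $s=w^{48a}$, the two roots of $us+v/s=\text{const}$ have product $v/u$. Comparing the products of the simple zeros gives $(v/u)^2=(v'/u')^2$. The same argument for $z$ gives $(v/\chi^2u)^2=(v'/\chi'^2u')^2$. Hence $\chi^4=\chi'^4$, that is,
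$$t'^2=t^2\qquad\text{or}\qquad t'^2=4-t^2.$$

By symmetry, this alternative holds in each coordinate of every pair in $\mathcal R$ with six generic coordinates. Apply it to the second coordinates of $(P_w,Q_w)$. One of the two equations must hold identically in $w$. The second would say that $y(P_w)^2-4=-y(Q_w)^2$, although the left side has simple zeros. So $y(Q)=\pm y(P)$, and likewise for the other coordinates. Thus $Q=\varepsilon P$ for a diagonal sign matrix $\varepsilon$.

If $\varepsilon\notin H$, then $\varepsilon$ does not preserve the irreducible surface $\Su$, so there are only $O(p)$ pairs $(P,\varepsilon P)$. On the other hand, the pairs in $\mathcal R$ not of the form $(P,hP)$ make up a $G$-invariant set. If it were nonempty, its two projections onto $\Omega$ would have fibers of constant size. It would then contain $\gg p^2$ pairs with six generic coordinates, a contradiction.
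\end{proof}

We use the following consequence of a theorem of Guralnick and Magaard \cite[Theorem 1]{GM}; see also \cite[Section 4]{MP}.

\begin{theorem}\label{th:GM}
Suppose that a primitive group of large degree contains an element of order greater than two which fixes at least half of the points. Then, for some $l\ge5$, $1\le j<l/2$, and $r\ge1$, it lies between $\Alt(l)^r$ and $\Sym(l)\wr\Sym(r)$, acting on the $r$-tuples of $j$-subsets of an $l$-set.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{prop:alt}]
The two points of any pair in the $\mathcal N$-orbit of $(P,hP)$ have the same stabilizer in $G$. Such a pair is not mixed, since otherwise some $D_i^{(p-1)/2}$ would fix just one of its points. By Lemma \ref{lem:pairs}, $\mathcal N$ therefore acts on $\Ob$. By the same lemma, every nontrivial orbit of a point stabilizer in this action has size $\gg m$.

We claim that the action is primitive. A system of blocks of size greater than one has $O(1)$ blocks, so a bounded power of each element of $\mathcal N$ preserves every block. View a block as a subset of $\Omega$. It has $\gg p^2$ points, so it contains one with generic first coordinate. By $(*)$ and $(**)$ it contains points whose second coordinates are of either type. So each of $D_2^{(p-1)/2}$ and $D_2^{(p+1)/2}$ fixes a point of the block, and hence $D_2$ preserves the block. By symmetry so does $D_1$, and the block is all of $\Omega$.

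Every point is fixed by one of the two elements $D_1^{p(p\pm1)/2}$, and both have large order on $\Ob$ by Lemma \ref{lem:large}(2). So Theorem \ref{th:GM} applies. In the groups it lists, a point stabilizer preserves the set of $rj(l-j)$ tuples obtained by exchanging one element of one subset. This number is $o(m)$ unless $r=j=1$. Hence $\mathcal N$ induces at least $\Alt(m)$, and so does its transitive normal subgroup $G$.
\end{proof}

\section{Prime Powers}\label{sec:powers}
Let $\Omega(p^n)$ be the preimage of $\Omega$ in $\Su(\Z/p^n\Z)$. To combine different primes later, we need transitivity for normal subgroups.

\begin{proposition}\label{prop:normal}
Let $K$ be a normal subgroup of $\Gamma^+$ which acts nontrivially on $\Ob$. For all $n\ge1$ and $r\le m-5$, the group $K$ is transitive on the separated $r$-tuples in $\Omega(p^n)$.
\end{proposition}

\subsection{Lifting Modulo $p^2$}
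Call $P=(x_0,y_0,z_0)\in\Omega$ \textit{good} if $F_z(P)\ne0$ and all coordinates of $P$, $D_1^{\pm1}P$, and $D_2P$ are regular. All but $O(p)$ points are good. The $\Z_p$-points above a good $P$ are parameterized by $(\xi,\eta)\in\Z_p^2$, where
$$x=\tilde x_0+p\xi,\qquad y=\tilde y_0+p\eta.$$
An element of the stabilizer $\Gamma^+_P$ acts by power series whose terms of degree $d$ are divisible by $p^{d-1}$. In particular it acts by an affine map on the plane $\F_p^2$ of lifts modulo $p^2$. If $x_0=\chi_0+\chi_0^{-1}$, then $\chi\equiv[\chi_0]\bigl(1+p\xi/(\chi_0-\chi_0^{-1})\bigr)\pmod{p^2}$. So by \eqref{eq:param} and \eqref{eq:Fz}, on this plane
\begin{equation}\label{eq:shear}
D_1^{p^2-1}(\xi,\eta)=\Bigl(\xi,\ \eta-\frac{2F_z(P)}{x_0^2-4}\,\xi\Bigr),\qquad
D_2^{p^2-1}(\xi,\eta)=\Bigl(\xi-\frac{2F_z(P)}{y_0^2-4}\,\eta,\ \eta\Bigr).
\end{equation}

\begin{lemma}\label{lem:affine}
The group induced by $\Gamma^+_P$ on this plane contains $\SL_2(\F_p)$ and all translations.
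\end{lemma}
\begin{proof}
The maps \eqref{eq:shear} generate $\SL_2(\F_p)$. If some element moves the origin, its commutator with $-1$ is a nonzero translation, and the lemma follows. Suppose instead that the origin is fixed. Its $\Gamma^+$-orbit $\mathcal O\subset\Omega(p^2)$ then reduces bijectively onto $\Omega$.

Put $R=\overline\Z_p/p^2$. By a \textit{lift} of $\Omega$ we mean parameters in $R$ reducing to the given ones, together with a $\Gamma^+$-orbit on their surface which reduces bijectively onto $\Omega$. We claim that there is at most one lift. Let $Q$ be a point of a lift whose first coordinate reduces to a regular $t$. Then $D_1^{p^2-1}$ fixes $Q$ and $u$ is a unit, so $\chi^{2(p^2-1)}=1$. Hence $x(Q)=\tilde t$, and similarly for the other coordinates. This determines the point $Q=(x,y,z)$ above $P$, as well as $D_1^{\pm1}Q$ and $D_2Q$. These determine the parameters, through
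$$x(D_2Q)=A+yz-x,\qquad y(D_1Q)=B+xz-y,\qquad z(D_1^{-1}Q)=C+xy-z$$
and \eqref{eq:S}. The claim follows.

By \eqref{eq:glue}, the points of $\mathcal O$ come from representations whose eigenvalues $\lambda_j$ are units of bounded degree. Write $\lambda_j=\omega_j(1+\pi_j)$, where $\omega_j$ is the Teichm\"uller part. A bounded power of $\pi_j$ vanishes in $R$. So the parameters $\mathbf A(c)\in R^4$ attached to the eigenvalues $\omega_j(1+\pi_j)^c$ are polynomials of bounded degree in $c\in\Z_p$. Let $\sigma$ be given by Proposition \ref{prop:rotation} for the $\omega_j$. Then $\sigma^{12}$ preserves $\Omega$, and so carries $\mathcal O$ to a lift with parameters $\mathbf A(w_+^{48})$. By uniqueness, $\mathbf A(c)=\mathbf A(1)$ for at least $(p-1)/48$ values of $c$ that are distinct modulo $p$. Hence $\mathbf A$ is constant, and $\mathbf A(1)=\mathbf A(0)$.

We may therefore take $\lambda_j=\omega_j$, and Proposition \ref{prop:rotation} applies modulo $p^2$. Choose $w_\pm$ congruent to $1$ modulo $p$ but not modulo $p^2$. The resulting $\sigma$ fixes $P$, so it preserves $\Omega$, and by uniqueness it preserves $\mathcal O$. It must then fix all of $\mathcal O$ that lies above the regular conics $C_1(t)$. But for a free $t$ and a suitable $\iota$, it rotates the conic $x=\tilde t$ by $w_\epsilon^{4a}\not\equiv1\pmod{p^2}$. This is a contradiction.
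\end{proof}

\subsection{Normal Subgroups}
\begin{lemma}\label{lem:transitive}
Proposition \ref{prop:normal} holds for $r=1$.
\end{lemma}
\begin{proof}
By Proposition \ref{prop:alt}, $K$ is transitive on $\Ob$. So $H$ is transitive on the set of $K$-orbits in $\Omega$. As $\Gamma^+$ commutes with $H$, an element of $\Gamma^+$ which preserves one $K$-orbit preserves them all. The elements $D_i^{(p\pm1)/2}$ all have fixed points in $\Omega$, by $(*)$ and $(**)$. Thus $\Gamma^+$ preserves each $K$-orbit, and $K$ is transitive on $\Omega$.

Let $P$ be good, and suppose that $K_P$ acts trivially on the lifts of $P$ modulo $p^2$. The element $\gamma=D_1^{p^2-1}D_2^{p^2-1}$ fixes every good point. If $k\in K$ and $kP$ is good, then $\gamma^{-1}k^{-1}\gamma k\in K_P$. So the differential of $\gamma$ has the same trace at all good points. By \eqref{eq:shear} this trace is
$$2+\frac{4F_z^2}{(x^2-4)(y^2-4)}.$$
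As there are $\gg p^2$ good points, the polynomial $F_z^2$ in \eqref{eq:Fz} is a constant multiple of $(x^2-4)(y^2-4)$. This forces the Cayley parameters, which are excluded.

So $K_P$ induces a nontrivial normal subgroup of the group in Lemma \ref{lem:affine}, and hence all translations. Let $k\in K_P$ induce translation by $\mathbf v$. In the coordinates $\mathbf x=(\xi,\eta)$ we have $k(\mathbf x)=\mathbf x+\mathbf v+p\,h(\mathbf x)$, where $h$ has degree at most two modulo $p$. Since $p>3$, the sum $\sum_{i<p}h(\mathbf x+i\mathbf v)$ vanishes modulo $p$. Hence $k^p(\mathbf x)\equiv\mathbf x+p\mathbf v\pmod{p^2}$, and by induction
$$k^{p^j}(\mathbf x)\equiv\mathbf x+p^j\mathbf v\pmod{p^{j+1}}.$$
Thus $K_P$ is transitive on the lifts of $P$ modulo every power of $p$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:normal}]
We adapt the classical three-cycle argument of Jordan and Bochert. Consider the $m$ fibers of $\Omega(p^n)\to\Ob$. The \textit{support} of an element is the set of fibers which it does not fix pointwise. A \textit{three-cycle} is an element whose support consists of three fibers, permuted cyclically.

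The element $D_1^{p^n(p-\epsilon)/2}$ fixes every point whose first coordinate reduces to $\pm2$ or to a value of type $\epsilon$. So one of these two elements, say $g$, has support of size at most $m/2$. It acts nontrivially on $\Ob$ by Lemma \ref{lem:large}(2). Since $K$ induces at least $\Alt(m)$, there is $k\in K$ such that the supports of $g$ and $kgk^{-1}$ share exactly one fiber, which both elements move to other fibers. Their commutator is a three-cycle, and it lies in $K$.

Let $\mathcal T\subset K$ consist of the $\Gamma^+$-conjugates of this three-cycle and their inverses. Every set of three fibers is the support of an element of $\mathcal T$. For $J\subset\Ob$, let $K_J$ be generated by the elements of $\mathcal T$ supported in $J$. We claim that $K_J$ is transitive on the points above $J$ whenever $|J|\ge6$. For $J=\Ob$ this is Lemma \ref{lem:transitive}.

Assume the claim for some $J$ with $|J|\ge7$, and let $i\in J$. Join two points above $J\setminus\{i\}$ by a chain of nontrivial moves by generators of $K_J$. Each move changes the fiber. So the chain breaks into segments of one or two moves whose endpoints do not lie above $i$, and which pass through the fiber $i$ if they have two moves. The supports in one segment cover at most five fibers. If they include $i$, choose $h\in\mathcal T$ supported on $i$ and on two fibers in $J$ that they do not cover. Conjugating the segment by $h$ keeps its endpoints and removes $i$ from the supports. This proves the claim for $J\setminus\{i\}$.

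We can now move the entries of a separated tuple into place one at a time, fixing the fibers already used. At the last step $|J|=m-r+1\ge6$.
\end{proof}

\subsection{Points Above the Finite Orbits}
The next result completes the description of the orbits on $\Su(\Z/p^n\Z)$ when $\Su$ is smooth modulo $p$, since the fixed points of $\Gamma$ are the singular points.

\begin{proposition}
Let $\mathcal O\subset E(p)$ be a $\Gamma$-orbit with more than one point. Let $h\le\infty$ be the supremum of the $j$ for which $\mathcal O$ lifts to an orbit of the same size in $\Su(\Z/p^j\Z)$. Then exactly $\min(n,h)$ orbits in $\Su(\Z/p^n\Z)$ lie above $\mathcal O$.
\end{proposition}
\begin{proof}
After permuting coordinates, some $P=(x_0,y_0,z_0)\in\mathcal O$ has $F_z(P)\ne0$. Then $D_1$ and $D_2$ move $P$. As $|\mathcal O|<p$, it follows that $x_0,y_0\ne\pm2$. Use the coordinates $(\xi,\eta)\in\Z_p^2$ above $P$, with the maximum norm. The number $\chi^{2(p^2-1)}-1$ has the valuation of $p\xi$, and $u-v$ is a unit. So the orbit of $(\xi,\eta)$ under $D_1^{p^2-1}$ is dense in $\{\xi\}\times(\eta+\xi\Z_p)$, and symmetrically for $D_2$. Hence each sphere about the origin lies in one orbit closure.

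The stabilizer of $P$ acts by isometries. If the orbit closure of the origin meets a sphere, it contains the spheres of that radius about each of its points, and so the whole ball. The orbit closures are therefore one ball, possibly a point, and the spheres outside it. This ball consists of the points of the surface congruent to the origin modulo $p^h$, which gives the count.
\end{proof}

\section{Composite Moduli}\label{sec:composite}
\begin{lemma}\label{lem:independent}
Let $\Omega_p$ and $\Omega_\ell$ be large orbits modulo distinct large primes. For every $n$, the kernel of the action of $\Gamma^+$ on $\Omega_\ell(\ell^n)$ acts nontrivially on $\Ob_p$.
\end{lemma}
\begin{proof}
Suppose not, and let $K$ be the kernel of the action on $\Ob_\ell$. It induces an abelian group on $\Omega_\ell$. Its elements that fix $\Omega_\ell$ act by affine maps on each plane of lifts modulo $\ell^2$. Those that fix $\Omega_\ell(\ell^2)$ induce an $\ell$-group. So every nonabelian composition factor of the group induced by $K$ on $\Omega_\ell(\ell^n)$ is a section of $\operatorname{GL}_2(\F_\ell)$, and has abelian Sylow $3$-subgroups. By Proposition \ref{prop:alt}, $K$ acts trivially on $\Ob_p$.

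The alternating or symmetric group induced on $\Ob_p$ is thus a quotient of the one induced on $\Ob_\ell$. Hence $\Ob_p$ and $\Ob_\ell$ are isomorphic $\Gamma^+$-sets. This conclusion is symmetric, so we may assume $p<\ell$. Comparing sizes gives $\ell\ll p$. Each of the two cycle lengths modulo $p$ in Lemma \ref{lem:large}(2) must divide $\ell-1$, $\ell$, or $\ell+1$. So
$$\ell+e_1=s_1(p-1),\qquad\ell+e_2=s_2(p+1),$$
where $|e_i|\le1$ and the $s_i\in\frac18\Z$ are bounded. For large $p$ this forces $s_1=s_2$, and then $2s_1=e_2-e_1\le2$. But $s_1>1$ since $\ell>p$.
\end{proof}

If two normal subgroups act nontrivially on $\Ob_p$, so does their intersection, because it contains their commutator and the alternating group is perfect.

\begin{proof}[Proof of Theorems \ref{th:main} and \ref{th:multiple}]
Write $N=\prod p^{n_p}$, and choose a large orbit $\Omega_p$ for each $p\mid N$. In the nondegenerate case $\Omega_p=\Su^*(p)$ by Proposition \ref{prop:opening}. Proposition \ref{prop:alt} gives the assertion about alternating groups. Let $K_p$ be the kernel of the action of $\Gamma^+$ on $\prod_{\ell\ne p}\Omega_\ell(\ell^{n_\ell})$. By Lemma \ref{lem:independent} and the observation above, $K_p$ acts nontrivially on $\Ob_p$. By Proposition \ref{prop:normal}, it is transitive on the separated $r$-tuples in $\Omega_p(p^{n_p})$. So a tuple can be moved into place at one prime without disturbing the others, and the Chinese remainder theorem finishes the proof.
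\end{proof}

\begin{proof}[Proof of Theorem \ref{th:adelic}]
Choose $p_1\ge p_0$ so that for all $p>p_1$ the parameters are nondegenerate modulo $p$ and $P$ reduces into a large orbit $\Omega_p$. This is possible because $\Gamma P$ is infinite and $E(p)$ is bounded. Let $\Sigma$ consist of the primes up to $p_1$ and the finitely many others with $|\Ob_p|\le p_1^3$.

For $\ell\le p_1$, the composition factors of the group induced on $\Su(\Z/\ell^n\Z)$ are sections of $\Sym(\ell^3)$. Together with Lemma \ref{lem:independent}, this shows that for $p\notin\Sigma$ and any $\ell\ne p$, the kernel of the action on $\Gamma P$ modulo $\ell^n$ is nontrivial on $\Ob_p$. The preceding proof then gives the product formula, with $U$ the closure of $\Gamma P$ in $\prod_{\ell\in\Sigma}\Su(\Z_\ell)$.

We show that $U$ is open. Since $\Gamma P$ surjects onto $\Omega_p$ for large $p$, it contains a point $Q$ with $|x|,|y|>2$ and $F_z\ne0$. The twist $D_1$ acts on $(y,z,1)$ by a matrix in $\SL_3(\Z[x])$, and similarly for $D_2$. Choose $d\geq 1$ so that, for each $\ell\in\Sigma$, the $d$th powers of these matrices are trivial modulo $\ell^2$ at all integer arguments. The $\ell$-adic logarithm and exponential then extend
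$$(s,s')\mapsto D_1^{ds}D_2^{ds'}Q$$
to a locally analytic map $\Z_\ell^2\to\Su(\Z_\ell)$. At the origin, $\partial x/\partial s=0$ and
$$\frac{\partial y}{\partial s}=\frac{F_z\log\chi^{2d}}{\chi-\chi^{-1}}.$$
This is nonzero, because $|x|>2$ implies that $\chi$ is not a root of unity. The same holds for $s'$ with $x$ and $y$ exchanged. So the image contains a neighborhood of $Q$. As $\Z^2$ is dense in $\prod_{\ell\in\Sigma}\Z_\ell^2$, the set $U$ has an interior point. It is an orbit of the profinite completion of $\Gamma$, so it is open.

Finally, the existence of an orbit of bounded size is expressed by finitely many systems of polynomial equations over $\Z$. If these have no complex solution, they have none modulo large primes. Then $E(p)$ is empty for all large $p$, and the closure is open.
\end{proof}

\section{Modifications for Degenerate Parameters}\label{sec:deg}
\begin{proof}[Proof of Lemma \ref{lem:large} in the degenerate case]
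Normalize so that $A=B$ and $4D+A^2=8C+16$ in $\F_p$. The sets $\Su_j(p)$ are defined by the Legendre symbol of $z+2$ and, if $C=\pm A$, also by that of $2\pm x$, wherever these symbols are nonzero. By \cite[Theorem 1.6]{KN}, each $\Su_j(p)$ contains an orbit $\Omega$ which omits $O(p^{1/2})$ of its points. These are our large orbits.

We have $f_1(t)=(t^2-4)^2\lambda^2$, where $\lambda=(t^2-\frac A2t-C-4)/(t^2-4)$. On a regular conic $C_1(t)$ of type $\epsilon$, formula \eqref{eq:param} becomes
$$z+2=\lambda(w+2+w^{-1}),\qquad w=\chi u/\lambda\in\T_\epsilon.$$
For $w\ne-1$, the element $w+2+w^{-1}$ is a square in $\F_p$ exactly when $w$ is a square in $\T_\epsilon$. So each value of the symbol of $z+2$ is taken on half of the conic, up to one point. In the same way, the symbol of $2\pm t$ records whether $\pm\chi$ is a square in $\T_\epsilon$. It follows that $\Omega$ contains $\gg p$ points of every regular conic whose $t$ is allowed by $\Su_j(p)$, and that $\gg p$ values of each type are allowed. Hence $|\Omega|\gg p^2$. Taking $\pm\chi$ to be a generator of $\T_\epsilon$, or the square of one, proves (2).

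The two fixed points $u=v=\pm\lambda$ of $V_3$ have $z+2=\lambda(2\pm t)$. For one of the two types, $4-t^2$ is a nonresidue, so these points have opposite symbols. Thus $\Su_j(p)$ contains $\gg p$ fixed points of $V_3$. One of them lies in $\Omega$, so $\Gamma^+$ is transitive. Lastly, $H$ is nontrivial only if $A=B=0\ne C$. It then fixes $z$, and so preserves $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:degenerate}]
By Proposition \ref{prop:opening}, the large orbits are exactly the sets $\Su_j(p)$. The proofs in Section \ref{sec:composite} apply to any choice of large orbits, and used nondegeneracy only to identify $\Omega_p$ with $\Su^*(p)$.
\end{proof}

\end{document}
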